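\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\MM}{\mathbf M}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Sparse domination fails only by logarithms]{Sparse domination of the bi-parameter Hilbert transform fails only by logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
B.~Hu proved that the bi-parameter Hilbert transform has no $(1,1)$ sparse bound over rectangles. We show that sparse domination still fails with $L(\log L)^a$ and $L(\log L)^b$ averages when $a+b<1$, and that it holds when $a$ and $b$ are large. In particular, the $(r,s)$ sparse bound holds for all $r,s>1$. The positive result is valid in any number of parameters, for every sublinear operator whose $L^2(w)$ norm grows at most polynomially in the rectangular $A_2$ characteristic.
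\end{abstract}
\maketitle

\section{Introduction}

A \emph{rectangle} in $\R^d$ is a product of $d$ bounded half-open intervals. A family $\cS$ of rectangles is \emph{sparse} if there are disjoint sets $E_R\subset R$, $R\in\cS$, with $|E_R|\ge|R|/2$. We write $\av f_R$ for the average over $R$, $\MM$ for the strong maximal operator, and $[w]_{A_2}=\sup_R\av w_R\av{w^{-1}}_R$. The bi-parameter Hilbert transform $\HH=H\otimes H$ is convolution with $\mathrm{p.v.}\,(\pi^2x_1x_2)^{-1}$ on $\R^2$.

An operator $T$ has an \emph{$(r,s)$ sparse bound} if, for all bounded compactly supported $f,g$, there is a sparse $\cS$ with
\[
|\av{Tf,g}|\le C\sum_{R\in\cS}|R|\av{|f|^r}_R^{1/r}\av{|g|^s}_R^{1/s},
\]
where $C$ is independent of $f,g$. We use a finer scale. For $a\ge0$ let $\varphi_a(t)=t\log^a(e+t)$, and put
\[
\|f\|_{a,R}=\inf\{t>0:\av{\varphi_a(|f|/t)}_R\le1\},\qquad
\Lambda^{a,b}_\cS(f,g)=\sum_{R\in\cS}|R|\,\|f\|_{a,R}\|g\|_{b,R}.
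\]
Thus $\Lambda^{0,0}_\cS$ is the $(1,1)$ sparse form. For $r>1$ and $\alpha=\av{1_F}_R$,
\begin{equation}\label{orlicz}
\av{|f|}_R\le\|f\|_{a,R}\lesssim_{a,r}\av{|f|^r}_R^{1/r},
\qquad \|1_F\|_{a,R}\simeq_a\alpha\log^a(e/\alpha).
\end{equation}

\subsection*{Previous results}
Barron, Conde-Alonso, Ou and Rey \cite{BCOR} showed that the dyadic strong maximal function has no $(1,1)$ sparse bound, even if the average of $f$ is replaced by an $L(\log L)^a$ average with $a<1/2$. Hu \cite{Hu} proved that $\HH$ has no $(1,1)$ sparse bound. He used random signs on lattices built from $\Z[\sqrt2]$ to obtain $f_n,g_n\in C_c^\infty((0,1)^2)$ with $\av{\HH f_n,g_n}\gtrsim\sqrt n$ and $\sup_\cS\Lambda^{0,0}_\cS(f_n,g_n)\lesssim1$.

The known positive results contain an additional nonlocal operator. Barron and Pipher \cite{BP} dominate bi-parameter operators by sparse forms of square functions. Conde-Alonso, Lorist and Rey \cite{CLR} dominate the dyadic strong maximal function by a maximal median of a sparse maximal function. Following \cite{CLR}, Hu asks whether $\HH$ has some suitable sparse bound.

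For $1<r,s<\infty$ with $1/r+1/s\le1$, an $(r,s)$ bound for $\HH$ follows from $L^r$ boundedness, using one large rectangle. To my knowledge, no $(r,s)$ bound with $1/r+1/s>1$ was known for $\HH$.

\subsection*{New results}
The main theorem gives sparse domination by purely local averages.

\begin{thm}\label{A}
Let $T$ be a sublinear operator on $L^2(\R^d)$. Suppose that for some $A,\gamma\ge0$,
\begin{equation}\label{hyp}
\|Tf\|_{L^2(w)}\le A[w]_{A_2}^{\gamma}\|f\|_{L^2(w)}
\end{equation}
for all weights with $[w]_{A_2}<\infty$ and all $f\in L^2\cap L^2(w)$. There are $\kappa,C$, depending only on $d$ and $\gamma$, such that for all bounded compactly supported $f,g$ there is a finite sparse family $\cS$ of rectangles with
\[
\int|Tf||g|\le CA\,\Lambda_\cS^{\kappa,\kappa}(f,g).
\]
In particular, $T$ has an $(r,s)$ sparse bound for all $r,s>1$.
\end{thm}

Almost every coordinate slice of $w$ has one-dimensional $A_2$ characteristic at most $[w]_{A_2}$. Iterating the one-dimensional linear $A_2$ bounds \cite{Buc,Pe,Hy} therefore gives \eqref{hyp}, with $\gamma=d$, for $\MM$, for $H\otimes\dots\otimes H$, and for all tensor products of Calder\'on--Zygmund operators on $\R$.

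The second theorem improves Hu's $\sqrt n$ to $n$, on lattices with the same exponential number of points, and extends the failure to logarithmic averages.

\begin{thm}\label{B}
For all large $n$ there are real $f_n,g_n\in C_c^\infty((0,1)^2)$ such that
\[
\av{\HH f_n,g_n}\ge cn,\qquad \Lambda_\cS^{a,b}(f_n,g_n)\le C_{a,b}\,n^{a+b}
\]
for all $a,b\ge0$ and all sparse $\cS$. Hence $\HH$ is not dominated by the forms $\Lambda^{a,b}_\cS$ if $a+b<1$.
\end{thm}

So the infimum of the $\kappa$ for which the forms $\Lambda^{\kappa,\kappa}_\cS$ dominate $\HH$ is finite and at least $1/2$. We do not determine its value, and we do not decide the $(1,s)$ bounds with $1<s<\infty$.

The main step is an approximate Coifman--Rochberg theorem for rectangles, proved in Section~\ref{sec:halo}. The exact theorem is false in this setting \cite{So}. In Section~\ref{sec:log} we deduce a $(1,1)$ bound with a polynomial loss and an exponentially small error. Section~\ref{sec:loc} removes the error and proves Theorem~\ref{A}. Section~\ref{sec:ex} proves Theorem~\ref{B}.

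\subsection*{A convention}
Many estimates involve an integer $n\ge2$, a loss $n^C$ and an error $2^{-n}$. It suffices to prove such an estimate for large $n$, with loss $Cn^C$ and error $Cn^C2^{-cn}$. One then replaces $n$ by a fixed large multiple of $n$ and enlarges $C$. We do this without further comment.

\section{Dyadic preliminaries}

Fix a dyadic grid in each coordinate. Constants never depend on the grids. The letter $P$ denotes a dyadic rectangle, and $h_P$ is its $L^2$-normalized tensor Haar function. Let $M$ be the dyadic strong maximal operator and $M_i$ the dyadic maximal operator in the $i$th variable. Then $M_i\le M\le M_1\cdots M_d$ almost everywhere, with the factors in any order, and $\|M\|_{p\to p}\le(p')^d$. Put
\[
N=M_{d-1}\cdots M_1\qquad(N=\mathrm{Id}\text{ if }d=1).
\]

A sequence $\mu_P\ge0$ is \emph{$K$-Carleson} if $\sum_{P\in\cP}\mu_P\le K|\bigcup\cP|$ for every finite family $\cP$. The layer-cake formula then gives
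\begin{equation}\label{emb}
\sum_P\mu_Pa_P\le K\int\sup_Pa_P1_P\qquad(a_P\ge0).
\end{equation}
The first lemma is a form of the product John--Nirenberg inequality \cite{ChF}.

\begin{lem}\label{JN}
Let $b\in L^2$ be real and suppose $\mu_P=\av{b,h_P}^2$ is $K$-Carleson. For $q\ge2$,
\[
|\{(Mb)^2>2(2q)^{3d}K\}|\le2^{-q}K^{-1}\|b\|_2^2 .
\]
\end{lem}

\begin{proof}
Let $(Sb)^2=\sum_P\mu_P1_P/|P|$. For $\phi\ge0$, H\"older's inequality and \eqref{emb} give
\[
\int(Sb)^2\phi=\sum_P\mu_P\av\phi_P\le\|b\|_2^{2/q}K^{1/q'}\|M\phi\|_{q'}
\le q^d\|b\|_2^{2/q}K^{1/q'}\|\phi\|_{q'}.
\]
For $p\ge2$, the $L^p$ norm of a Hilbert-space-valued martingale is at most $p-1$ times that of its square function \cite{Bur}. Applying this in each variable gives $\|Mb\|_{2q}\le(2q)^d\|Sb\|_{2q}$. Hence $\|Mb\|_{2q}^{2q}\le(2q)^{3dq}K^{q-1}\|b\|_2^2$. Apply Chebyshev's inequality.
\end{proof}

The \emph{system truncated at level $\ell$} consists of $e_I=h_I$ for $|I|>2^{-\ell}$, $e_I=|I|^{-1/2}1_I$ for $|I|=2^{-\ell}$, and $e_I=0$ for smaller dyadic intervals. Its tensor products are denoted by $e_P$.

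\begin{lem}\label{bessel}
Let $m\ge2$, $2^{-m}\le\sigma\le2$, let $\phi\in L^2$ be real, and let $\Omega$ be measurable. Then
\[
\sum_{P\subset\Omega}\frac{\av{\phi,h_P}^2}{\av\sigma_P}\le(17m)^d\int_\Omega\frac{\phi^2}\sigma .
\]
The same holds with $e_P$ in place of $h_P$.
\end{lem}

\begin{proof}
Replacing $\phi$ by $\phi1_\Omega$, we may take $\Omega=\R^d$. Let $d=1$, $\theta=1-1/m$, and $B(x,y)=x^2y^{-\theta}$ for $y>0$. With $t=x\zeta/y$, the second derivative of $B$ in the direction $(\xi,\zeta)$ is
\[
y^{-\theta}\big(2\xi^2-4\theta\xi t+\theta(1+\theta)t^2\big)
\ge2\frac{1-\theta}{1+\theta}\,\xi^2y^{-\theta}\ge\frac{\xi^2y^{-\theta}}m .
\]
So $B$ is convex, and for $|\zeta|<y$,
\[
\tfrac12B(x+\xi,y+\zeta)+\tfrac12B(x-\xi,y-\zeta)-B(x,y)\ge\frac{\xi^2y^{-\theta}}{4m}.
\]
Apply this to the averages of $(\phi,\sigma)$ over $I$ and its two halves, multiply by $|I|$, and sum. Telescoping and Jensen's inequality give
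\[
\sum_I\av{\phi,h_I}^2\av\sigma_I^{-\theta}\le4m\int\phi^2\sigma^{-\theta}.
\]
Since $y^{1/m}\in[1/2,2]$ for $y\in[2^{-m},2]$, the Haar estimate holds with constant $16m$. The noncancellative terms of the truncated system add at most $\int\phi^2/\sigma$, by Cauchy--Schwarz.

For $d>1$, fix the first side $I$ and apply the $(d-1)$-dimensional estimate to the functions $y\mapsto\av{\phi(\cdot,y),h_I}$ and $y\mapsto\av{\sigma(\cdot,y)}_I$. Then sum over $I$ for each $y$, using the case $d=1$. The truncated system is treated in the same way.
\end{proof}

\begin{lem}\label{CF}
Let $u\ge0$ and let $\cP$ be a finite family with union $\Omega$. If $\av{Nu}_P\le\lambda$ for all $P\in\cP$, then $\int_\Omega u\lesssim\lambda|\Omega|$.
\end{lem}

\begin{proof}
We use the C\'ordoba--Fefferman selection \cite{CoF}. Order $\cP$ by decreasing length of the last side. Select $P$ if the previously selected rectangles cover at most half of it. The selected rectangles have total measure at most $2|\Omega|$. Let $\Omega'$ be their union.

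If an earlier rectangle meets $P$, its last side contains that of $P$. So if $P$ is not selected, $\Omega'$ covers more than half of every slice $P\cap\{x_d=t\}$. Hence $M_1\cdots M_{d-1}1_{\Omega'}>1/2$ on $\Omega$. Iterating the Fefferman--Stein inequality $\int(M_i\phi)^2u\lesssim\int\phi^2M_iu$ \cite{FS}, we get
\[
\int_\Omega u\le4\int(M_1\cdots M_{d-1}1_{\Omega'})^2u\lesssim\int_{\Omega'}Nu\le2\lambda|\Omega|.\qedhere
\]
\end{proof}

\section{An approximate Coifman--Rochberg theorem}\label{sec:halo}

Let $\cU=\{u\in L^2(\R^d):0\le u\le1\}$. For maps $X,Y:\cU\to\cU$, write $X\preceq Y$ if there is $C$ such that
\[
\big|\{Xu>\max(n^CYu,\,2^{-n})\}\big|\le2^{-n}\|u\|_2^2
\qquad\text{for all }u\in\cU,\ n\ge2 .
\]
A \emph{word} is a finite composition of the $M_i$. Juxtaposition denotes composition, and $X^\eta\cdot Z^{1-\eta}$ is the map $u\mapsto(Xu)^\eta(Zu)^{1-\eta}$. For fixed $0<\eta<1$ we have the following rules.
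\begin{enumerate}
\item[(a)] The relation $\preceq$ is transitive.
\item[(b)] If $X\preceq Y$, then $X^\eta\cdot Z^{1-\eta}\preceq Y^\eta\cdot Z^{1-\eta}$ for every $Z:\cU\to\cU$.
\item[(c)] If $X\preceq Y^\eta\cdot X^{1-\eta}$, then $X\preceq Y$.
\item[(d)] If $X\preceq Y$, then $XV\preceq YV$ for every word $V$.
\item[(e)] If $X\preceq Y$, then $MX\preceq MY$.
\end{enumerate}
Rules (a)--(c) are pointwise computations outside the exceptional sets. Rule (d) follows from $\|Vu\|_2\lesssim\|u\|_2$. For (e), let $E$ be the exceptional set. Then $MXu\le n^CMYu+2^{-n}+M1_E$, and $|\{M1_E>2^{-n/4}\}|\lesssim2^{-n/2}\|u\|_2^2$.

\begin{lem}\label{step}
For $1\le i\le d$ we have $MM_i\preceq M^{1/2}\cdot(MN)^{1/2}$.
\end{lem}

\begin{proof}
Fix $u\in\cU$ and a large $n$. Write points as $(x,y)$, where $x$ is the $i$th coordinate. Define $g_k(\cdot,y)$ by replacing $u(\cdot,y)$ with its average on each maximal dyadic interval on which that average exceeds $2^{-k}$. Then $0\le g_k\le M_iu$, and $g_k>2^{-k}$ wherever $M_iu>2^{-k}$. Each Haar coefficient of $g_k(\cdot,y)$ is either zero or equal to that of $u(\cdot,y)$. So $v=\sum_{k=1}^{n+1}g_k$ satisfies $\|v\|_2\lesssim n\|u\|_2$ and
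\begin{equation}\label{v}
M_iu\le2^{-n-1}+2v,\qquad|\av{v(\cdot,y),h_I}|\le(n+1)|\av{u(\cdot,y),h_I}|.
\end{equation}

Fix $\beta,\lambda\in\{2^{-k}:0\le k\le3n\}$. Let $E_{\beta,\lambda}=\{Mu\le\beta,\ MNu\le\lambda\}$, and let $\cG$ be the family of dyadic rectangles meeting this set. Put $\sigma=u+\beta$. Every $P\in\cG$ has $\av\sigma_P\le2\beta$ and $\av{Nu}_P\le\lambda$.

Let $\cP\subset\cG$ be finite, with union $\Omega$. Apply Lemma~\ref{bessel} in $y$, then \eqref{v}, then Lemma~\ref{bessel} in $x$, and finally Lemma~\ref{CF}:
\begin{align*}
\frac1{2\beta}\sum_{P\in\cP}\av{v,h_P}^2
\le\sum_{P\subset\Omega}\frac{\av{v,h_P}^2}{\av\sigma_P}
&\lesssim n^{d-1}\sum_I\int_{\{y:\,I\times\{y\}\subset\Omega\}}
\frac{\av{v(\cdot,y),h_I}^2}{\av{\sigma(\cdot,y)}_I}\,dy\\
&\lesssim n^{d+2}\int_\Omega\frac{u^2}\sigma
\le n^{d+2}\int_\Omega u\lesssim n^{d+2}\lambda|\Omega|.
\end{align*}
Thus Lemma~\ref{JN} applies to $b=\sum_{P\in\cG}\av{v,h_P}h_P$ with $K=Cn^{d+2}\beta\lambda\ge2^{-6n}$. Taking $q=8n$, we get $Mb\le n^C\sqrt{\beta\lambda}$ outside a set of measure $O(n^22^{-2n}\|u\|_2^2)$.

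If $R$ is dyadic and $\av{h_P}_R\ne0$, then $P\supset R$. Hence $\av v_R=\av b_R$ for all $R\in\cG$, and so $Mv\le Mb$ on $E_{\beta,\lambda}$.

Remove the exceptional sets for all $(3n+1)^2$ pairs $(\beta,\lambda)$. Let $z$ be a remaining point with $MM_iu(z)>2^{-n}$, and choose the smallest $\beta,\lambda$ with $z\in E_{\beta,\lambda}$. By \eqref{v},
\[
2^{-n}<MM_iu(z)\le4Mv(z)\le4n^C\sqrt{\beta\lambda}.
\]
Since $n$ is large, neither $\beta$ nor $\lambda$ equals $2^{-3n}$. Minimality gives $\beta\le2Mu(z)$ and $\lambda\le2MNu(z)$, which proves the lemma.
\end{proof}

\begin{thm}\label{halo}
For every word $V$ we have $MV\preceq M$. In particular $MN\preceq M$ and $MM\preceq M$.
\end{thm}

\begin{proof}
By (a), (d) and symmetry, it suffices to prove $MM_1\preceq M$. We induct on $d$. For $d=1$ this is Lemma~\ref{step}.

Let $d\ge2$ and let $M'$ be the dyadic strong maximal operator in the first $d-1$ variables. If $V$ is a word in $M_1,\dots,M_{d-1}$, the induction hypothesis on each slice gives $V\le M'V\preceq M'\le N$. By (e), $MV\preceq MN$.

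Put $N_i=M_i\cdots M_1$ and $N_0=\mathrm{Id}$. For $1\le i\le d-1$, Lemma~\ref{step} with (d), and the previous paragraph with $V=NN_{i-1}$, give
\[
MN_i\preceq(MN_{i-1})^{1/2}\cdot(MNN_{i-1})^{1/2}\preceq(MN_{i-1})^{1/2}\cdot(MN)^{1/2}.
\]
Iterating, $MN\preceq M^\eta\cdot(MN)^{1-\eta}$ with $\eta=2^{1-d}$. By (c), $MM_1\le MN\preceq M$.
\end{proof}

\section{A $(1,1)$ bound with a small error}\label{sec:log}

The next lemma is Solyanik's estimate (see \cite{HP}). We include its short proof.

\begin{lem}\label{sol}
Let $\Omega$ be a union of dyadic rectangles, with $|\Omega|<\infty$. If a set $E$ has density less than $\epsilon^d$ in each of them, then $|E\cap\Omega|\le d\epsilon|\Omega|$.
\end{lem}

\begin{proof}
Assume $\epsilon<1$. Let $Y_0=\Omega\setminus E$ and $Y_i=\{M_i1_{Y_{i-1}}>1-\epsilon\}$. Then $|Y_d|\le(1-\epsilon)^{-d}|Y_0|$. Let $I_1\times\dots\times I_d$ be one of the rectangles. By Markov's inequality and induction on $i$, if $E$ has density less than $\epsilon^i$ in a slice $I_1\times\dots\times I_i\times\{(x_{i+1},\dots,x_d)\}$ of this rectangle, then the slice lies in $Y_i$. Hence $\Omega\subset Y_d$, and $|\Omega\setminus E|\ge(1-\epsilon)^d|\Omega|$.
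\end{proof}

For the system truncated at level $\ell$, put $\mathbb Su=(\sum_P|\av{u,e_P}|^21_P/|P|)^{1/2}$. We iterate the Chang--Wilson--Wolff inequality, in the spirit of \cite{Pi}.

\begin{lem}\label{cover}
Let $0\le u\in L^2$ be constant on dyadic cubes of side $2^{-\ell}$. For $\lambda>0$ and $t\ge2$,
\[
|\{Mu>\lambda,\ \mathbb Su\le t^{-d}\lambda\}|\lesssim e^{-t^2/(8d)}\lambda^{-2}\|u\|_2^2 .
\]
\end{lem}

\begin{proof}
For a real function $\psi$ on a dyadic interval $I$, with dyadic square function $S\psi$, the inequality of \cite{CWW} states that
\[
|\{x\in I:\av\psi_I-\psi(x)\ge s,\ S\psi(x)\le s'\}|\le e^{-s^2/(2s'^2)}|I|.
\]
Let $\phi:\R\to\ell^2$ be constant on dyadic intervals of length $2^{-\ell}$, and let $|I|\ge2^{-\ell}$. Let $\psi$ be the component of $\phi$ in the direction of $\av\phi_I$. Since $\mathbb S\phi\ge\max(|\psi|,S\psi)$, taking $s=\|\av\phi_I\|/2$ and $s'=\|\av\phi_I\|/t$ gives
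\begin{equation}\label{cww}
|\{x\in I:\mathbb S\phi(x)<\|\av\phi_I\|/t\}|\le e^{-t^2/8}|I|.
\end{equation}

Let $R=I_1\times\dots\times I_d$ be dyadic, with all sides at least $2^{-\ell}$ and $\av u_R>\lambda$. Let $u_k(x_1,\dots,x_k)$ be the average of $u$ over $I_{k+1}\times\dots\times I_d$. Put $s_k=\mathbb Su_k$, computed in $k$ variables, so that $s_0=\av u_R$ and $s_d=\mathbb Su$. Fix $x_1,\dots,x_{k-1}$ and apply \eqref{cww} to
\[
\phi(x_k)=\big(|Q|^{-1/2}\av{u_k(\cdot,x_k),e_Q}\big)_{Q\ni(x_1,\dots,x_{k-1})}.
\]
Here $\|\av\phi_{I_k}\|=s_{k-1}$ and $\mathbb S\phi=s_k$. So $s_k\ge s_{k-1}/t$ outside a proportion $e^{-t^2/8}$ of $R$.

Therefore $\{\mathbb Su\le t^{-d}\lambda\}$ has density at most $de^{-t^2/8}$ in $R$. The union of all such $R$ is $\{Mu>\lambda\}$. Apply Lemma~\ref{sol} with $\epsilon=2e^{-t^2/(8d)}$.
\end{proof}

\begin{prop}\label{logM}
Let $u,v\in L^1$ with $0\le u,v\le1$, and put $M(u,v)=\sup_P\av u_P\av v_P1_P$. For $n\ge2$,
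\[
\int v\,Mu\le n^C\int M(u,v)+2^{-n}(\|u\|_1+\|v\|_1).
\]
\end{prop}

\begin{proof}
Replacing $u,v$ by their averages on dyadic cubes of side $2^{-\ell}$ does not increase the right side, and the left side is recovered as $\ell\to\infty$. So we may assume that $u$ is constant on these cubes. Let $n$ be large.

The set $\{Mu\le2^{-n}\}$ contributes at most $2^{-n}\|v\|_1$. Fix $\lambda=2^{-k}$ with $1\le k\le n$. By Theorem~\ref{halo} and Lemma~\ref{cover} with $t=n$, the inequalities
\[
MNu\le n^C\lambda,\qquad\mathbb Su>n^{-d}\lambda
\]
hold on $\{\lambda<Mu\le2\lambda\}$ outside a set of measure $O(2^{-n}\|u\|_1)$. That set contributes $O(2^{-n}\|u\|_1)$, because $vMu\le1$.

Let $E$ be the rest of $\{\lambda<Mu\le2\lambda\}$, and let $\cG$ be the family of dyadic rectangles meeting $E$. Put $\sigma=u+4^{-n}$ and
\[
\mu_P=\frac{\av{u,e_P}^2}{\lambda\av\sigma_P}\quad(P\in\cG),\qquad\mu_P=0\quad(P\notin\cG).
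\]
By Lemmas~\ref{bessel} and~\ref{CF}, this sequence is $n^C$-Carleson. Lemma~\ref{bessel} also gives $\sum_P\mu_P\lesssim n^d2^n\|u\|_1$. Hence, by \eqref{emb},
\begin{align*}
\int_Ev\,Mu\le\frac{2n^{2d}}\lambda\int_Ev\,(\mathbb Su)^2
&\le2n^{2d}\sum_P\mu_P\big(\av u_P+4^{-n}\big)\av v_P\\
&\le n^C\int M(u,v)+n^C2^{-n}\|u\|_1 .
\end{align*}
Sum over the $n$ values of $\lambda$.
\end{proof}

We now return to arbitrary rectangles. Define
\[
\cM_a(f,g)=\sup_R\|f\|_{a,R}\|g\|_{a,R}1_R,\qquad
\Phi(F,G)=\int\cM_0(1_F,1_G).
\]
The supremum is unchanged if restricted to rectangles with rational vertices. From now on $F$ and $G$ are sets of finite measure.

\begin{prop}\label{weight}
If $|F|>0$ and $n\ge2$, there is a weight $W\ge1_F$ such that $\MM W\le n^CW$ and
\[
\int_GW\le n^C\Phi(F,G)+2^{-n}(|F|+|G|)\qquad\text{for every }G.
\]
\end{prop}

\begin{proof}
First fix a product $\cD$ of dyadic grids. Let $u=1_F$ and $v=(MMu-n^CMu)_+$, with $C$ from Theorem~\ref{halo}. Then $v\le MMu\le1$, and $v\le2^{-n}$ outside a set of measure at most $2^{-n}|F|$. So
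\[
\|v\|_2^2\le2^{-n}|F|+2^{-n/2}\int(MMu)^{3/2}\lesssim2^{-n/2}|F|.
\]
Following Rubio de Francia, set $W^\cD=Mu+\sum_{k\ge0}2^{-k(d+1)}M^kv$. The series has $L^2$ norm at most $2\|v\|_2$. From $MMu\le n^CMu+v$ and Proposition~\ref{logM} we obtain
\begin{equation}\label{WD}
MW^\cD\lesssim n^CW^\cD,\qquad\int_GW^\cD\lesssim n^C\Phi(F,G)+2^{-n/4}(|F|+|G|).
\end{equation}

We remove the grid by geometric averaging, as in \cite{PWX}. Take the standard random dyadic grid in each coordinate, so that each generation is a uniformly distributed translate of the usual one. Let $\widehat R$ be the smallest dyadic rectangle containing a given rectangle $R$. An interval $I$ fails to lie in a dyadic interval of length $2^k$ with probability at most $2^{-k}|I|$. Hence $\widehat R$ exists almost surely, and $\E\log(|\widehat R|/|R|)\lesssim1$.

For $z\in R$ we have $|F\cap R|/|\widehat R|\le W^\cD(z)\le3$. Taking $R$ large shows that $W=\exp\E\log W^\cD$ is well defined and positive. Almost everywhere $1_F\le W\le\E W^\cD$, so \eqref{WD} gives the bound for $\int_GW$. For $z,z'\in R$, Jensen's inequality gives
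\[
\frac{W(z')}{W(z)}\lesssim\exp\E\log\frac{|R|\,W^\cD(z')}{|\widehat R|\,W^\cD(z)}
\le\E\frac{|R|\,W^\cD(z')}{|\widehat R|\,W^\cD(z)} .
\]
Averaging over $z'\in R$, we get $\av W_R/W(z)\lesssim\E\big[MW^\cD(z)/W^\cD(z)\big]\lesssim n^C$.
\end{proof}

Let $T$ be as in Theorem~\ref{A}, normalized so that $A=1$. Constants may now depend on $\gamma$.

\begin{cor}\label{logT}
There is $\rho=\rho(d,\gamma)$ such that, for $|f|\le1_F$ and $n\ge2$,
\[
\int_G|Tf|+\int\MM1_F\,\MM1_G\le n^\rho\,\Phi(F,G)+2^{-n}(|F|+|G|).
\]
\end{cor}

\begin{proof}
Assume $|F|,|G|>0$. Let $W\ge1_F$ and $Z\ge1_G$ be given by Proposition~\ref{weight}, and put $w=Z/W$. Then $\av w_R\le n^C\av Z_R/\av W_R$, and similarly for $w^{-1}$. So $[w]_{A_2}\le n^{2C}$. Both $T$ and $\MM$ satisfy polynomial $A_2$ bounds. By Cauchy--Schwarz, the left side is at most
\[
n^C\|1_F\|_{L^2(w)}\|1_G\|_{L^2(w^{-1})}\le n^C\Big(\int_FZ\Big)^{1/2}\Big(\int_GW\Big)^{1/2}.
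\]
Proposition~\ref{weight} bounds both integrals.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec:loc}

Put $\tau=\rho+3$ and $\kappa=\tau+3$. Define
\[
\Omega_n(F,G)=\{\cM_0(1_F,1_G)>2^{-n}\},\qquad
\Psi(F,G)=\sum_{n\ge1}n^\tau2^{-n}|\Omega_n(F,G)|.
\]
We first remove the error term in Corollary~\ref{logT}.

\begin{lem}\label{restricted}
If $|f|\le1_F$, then $\int_G|Tf|\lesssim\Psi(F,G)$.
\end{lem}

\begin{proof}
Assume $|F|,|G|>0$ and write $\Psi=\Psi(F,G)$. If $F'\subset F$, $G'\subset G$ and $\cM_0(1_{F'},1_{G'})\le2^{2-m}$ with $m\ge2$, then
\begin{equation}\label{gain}
\Phi(F',G')\le\sum_{n\ge m-1}2^{1-n}|\Omega_n(F,G)|\lesssim m^{-\tau}\Psi .
\end{equation}
Partition $F$ and $G$ into the sets
\[
F_i=F\cap\{2^{-i}<\MM1_G\le2^{1-i}\},\qquad G_j=G\cap\{2^{-j}<\MM1_F\le2^{1-j}\},\qquad i,j\ge1 .
\]
We claim that
\begin{equation}\label{size}
|G_j|\lesssim2^j\Psi,\qquad|F_i|\lesssim2^i\Psi .
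\end{equation}

Fix $j$ with $|G_j|>0$. The sets $F^i=F\cap\{2^{-i}<\MM1_{G_j}\le2^{1-i}\}$ partition $F$, and $|F^i|\lesssim4^i|G_j|$. A rectangle meeting both $F^i$ and $G_j$ has $\av{1_F}_R\av{1_{G_j}}_R\le2^{2-i-j}$. So \eqref{gain} applies to $(F^i,G_j)$ with $m=i+j$. Corollary~\ref{logT} with $n=K(i+j)$ gives
\[
2^{-j}|G_j|\le\sum_i\int\MM1_{F^i}\,\MM1_{G_j}
\le CK^\rho\sum_i(i+j)^{-3}\Psi+C\sum_i2^{-K(i+j)}4^i|G_j| .
\]
For a large fixed integer $K$, the last term is at most $2^{-j-1}|G_j|$ and can be absorbed. This proves the first bound in \eqref{size}. The second is symmetric.

In the same way, \eqref{gain} applies to $(F_i,G_j)$ with $m=i+j$. Since $T$ is sublinear and bounded on $L^2$, Corollary~\ref{logT} with $n=2(i+j)$ gives
\[
\int_G|Tf|\le\sum_{i,j}\int_{G_j}|T(f1_{F_i})|
\lesssim\sum_{i,j}\Big((i+j)^{-3}+4^{-i-j}(2^i+2^j)\Big)\Psi\lesssim\Psi.\qedhere
\]
\end{proof}

Now let $f,g$ be bounded and compactly supported. For $j,k\in\Z$, redefine
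\[
F_j=\{2^j<|f|\le2^{j+1}\},\qquad G_k=\{2^k<|g|\le2^{k+1}\},
\]
and put
\[
\Sigma_n=\sum_{j,k}2^{j+k}|\Omega_n(F_j,G_k)|,\qquad J=\int\cM_\kappa(f,g).
\]

\begin{lem}\label{levels}
For $n\ge1$ we have $\Sigma_n\lesssim2^nn^{1-\kappa}J$.
\end{lem}

\begin{proof}
Write $\Omega_{j,k}=\Omega_n(F_j,G_k)$. If $\alpha,\beta\le1$ and $\alpha\beta>2^{-n}$, then
\[
\alpha\beta\log^\kappa(e/\alpha)\log^\kappa(e/\beta)\ge\alpha\beta\log^\kappa\big(e/(\alpha\beta)\big)\gtrsim2^{-n}n^\kappa .
\]
So \eqref{orlicz} shows that, for a suitable $c>0$,
\begin{equation}\label{O}
\Omega_{j,m-j}\subset O_m:=\{\cM_\kappa(f,g)>c\,2^{m-n}n^\kappa\},\qquad
\sum_m2^m|O_m|\lesssim2^nn^{-\kappa}J .
\end{equation}
It remains to control the overlap of the sets $\Omega_{j,m-j}$ as $j$ varies.

\emph{A crude bound.} The set $\Omega_{j,k}$ is a union of rectangles in which both $F_j$ and $G_k$ have density greater than $2^{-n}$. Hence
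\begin{equation}\label{dens}
\MM1_{F_j\cap\Omega_{j,k}}>2^{-n}\quad\text{and}\quad\MM1_{G_k\cap\Omega_{j,k}}>2^{-n}\quad\text{on }\Omega_{j,k}.
\end{equation}
In particular $|\Omega_{j,m-j}|\lesssim4^n|F_j\cap O_m|$. The $F_j$ are disjoint, so
\begin{equation}\label{crude}
\Sigma_n\lesssim8^nJ\qquad\text{for every }n\ge1.
\end{equation}

\emph{Pairwise intersections.} Let $l\ge40n$ be an integer and $D=4l$. Put $F'=F_{j+D}\cap\Omega_{j+D,k-D}$ and $G'=G_k\cap\Omega_{j,k}$. Splitting $\cM_0(1_{F'},1_{G'})$ at height $2^{-l}$ gives
\[
\Phi(F',G')\le|\Omega_l(F',G')|+2^{-l/4}\int(\MM1_{F'}\,\MM1_{G'})^{3/4}.
\]
The last integral is $O(|F'|+|G'|)$, because $\MM$ is bounded on $L^{3/2}$. By \eqref{dens} and Corollary~\ref{logT} with parameter $l$,
\begin{align*}
|\Omega_{j+D,k-D}\cap\Omega_{j,k}|&\le4^n\int\MM1_{F'}\,\MM1_{G'}\\
&\lesssim4^nl^\rho\Big(|\Omega_l(F_{j+D},G_k)|+2^{-l/4}\big(|\Omega_{j+D,k-D}|+|\Omega_{j,k}|\big)\Big).
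\end{align*}
Multiply by $2^{j+k}$ and sum. By \eqref{crude} and $32^n\le2^{l/8}$,
\begin{equation}\label{pairs}
\sum_{j,k}2^{j+k}|\Omega_{j+D,k-D}\cap\Omega_{j,k}|
\lesssim4^nl^\rho\big(2^{-4l}\Sigma_l+2^{-l/4}\Sigma_n\big)\lesssim l^\rho2^{-l/8}J .
\end{equation}

\emph{Conclusion.} For any sets $U_j$ we have $\sum_j|U_j|\le|\bigcup_jU_j|+\sum_{j<j'}|U_j\cap U_{j'}|$. Apply this to $U_j=\Omega_{j,m-j}$, for each $m$ and each residue class of $j$ modulo $160n$. By \eqref{O} and \eqref{pairs},
\[
\Sigma_n\lesssim n\sum_m2^m|O_m|+\sum_{l\ge40n}l^\rho2^{-l/8}J\lesssim2^nn^{1-\kappa}J.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By sublinearity and Lemmas~\ref{restricted} and~\ref{levels},
\[
\int|Tf||g|\lesssim\sum_{j,k}2^{j+k}\Psi(F_j,G_k)=\sum_nn^\tau2^{-n}\Sigma_n\lesssim\sum_nn^{-2}J\lesssim J .
\]
The left side is finite. Put $a_R=\|f\|_{\kappa,R}\|g\|_{\kappa,R}$. By monotone convergence there is a finite family $\mathcal R$ with $\int|Tf||g|\lesssim\int\max_{R\in\mathcal R}a_R1_R$.

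We finish with the greedy selection of \cite{CoF,CLR}. Order $\mathcal R$ by decreasing $a_R$. Select $R$ if the previously selected rectangles cover at most half of it. The selected family $\cS$ is sparse. Let $U_t$ be the union of the $R\in\cS$ with $a_R>t$. Then $\{\max_{\mathcal R}a_R1_R>t\}\subset\{\MM1_{U_t}>1/2\}$, and so
\[
\int\max_{R\in\mathcal R}a_R1_R\lesssim\int_0^\infty|U_t|\,dt\le\sum_{R\in\cS}a_R|R|=\Lambda^{\kappa,\kappa}_\cS(f,g).
\]
The $(r,s)$ bounds follow from \eqref{orlicz}.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{sec:ex}

We use the lattices of \cite{Hu}, rescaled. In place of independent random signs we use a character, chosen by means of a Riesz product.

Let $\Gamma=\{(k+l\sqrt2,\,k-l\sqrt2):k,l\in\Z\}$ and $\nu(\xi)=\xi_1\xi_2$. For $\xi\in\Gamma\setminus\{0\}$, $\nu(\xi)$ is a nonzero integer. Let $\lambda=3+2\sqrt2$. Since $\lambda=1+2(1+\sqrt2)$, the points $u_j=(\lambda^j,\lambda^{-j})$, $1\le j\le n$, lie in $(1,1)+2\Gamma$. They satisfy $\nu(\pm u_j)=1$. Put
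\[
L=4\lambda^n,\qquad\delta=L^{-5},\qquad
\mathcal X=2\Gamma\cap[0,L]^2,\qquad\mathcal Z=\big((1,1)+2\Gamma\big)\cap[0,L]^2 .
\]
The sets $\mathcal X,\mathcal Z$ are disjoint and have $\simeq L^2$ points each. Distinct points of $\mathcal X\cup\mathcal Z$ differ by at least $1/L$ in each coordinate.

Let $r(\xi)$ be the number of pairs $(p,z)\in\mathcal X\times\mathcal Z$ with $p-z=\xi$. Then $r(\xi)\lesssim L^2$. Also $r(\pm u_j)\gtrsim L^2$, because every $z\in\mathcal Z\cap[L/4,3L/4]^2$ contributes.

Fix $\phi\in C_c^\infty((0,1)^2)$ with $0\le\phi\le1$ and $\int\phi=1/2$. For a character $\chi$ of the additive group $\Gamma$, let
\[
f=\sum_{p\in\mathcal X}\chi(p)\,\phi\Big(\frac{\cdot-p}\delta\Big),\qquad
g=\sum_{z\in\mathcal Z}\overline{\chi(z)}\,\phi\Big(\frac{\cdot-z}\delta\Big).
\]
Then $|f|\le1_F$ and $|g|\le1_G$, where $F=\mathcal X+(0,\delta)^2$ and $G=\mathcal Z+(0,\delta)^2$.

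\subsection*{The lower bound}
If $x\in z+(0,\delta)^2$ and $y\in p+(0,\delta)^2$, then $x_i-y_i=(z_i-p_i)(1+O(\delta L))$. So $1/\nu(x-y)=1/\nu(p-z)+O(\delta L)$. There are $O(L^4)$ pairs $(p,z)$, and therefore
\[
\int(\HH f)\,g=\frac{\delta^4}{4\pi^2}\big(\Theta(\chi)+O(1)\big),\qquad
\Theta(\chi)=\sum_{\xi\ne0}\frac{r(\xi)}{\nu(\xi)}\chi(\xi).
\]

For $s\in\{0,\pm1\}^n\setminus\{0\}$, let $\xi_s=\sum_js_ju_j$ and let $|s|$ be the number of nonzero entries. Suppose the first and last nonzero entries are in positions $i$ and $i+m$. Since $\sum_{k\ge1}\lambda^{-k}<1/4$,
\[
|\nu(\xi_s)|\ge\tfrac34\lambda^{i+m}\cdot\tfrac34\lambda^{-i}\ge\lambda^m/2 .
\]
In particular $\xi_s\ne0$. So for $0<\epsilon\le1/2$ the Riesz product $\prod_{j=1}^n(1+2\epsilon\operatorname{Re}\chi(u_j))$ is a probability density on the dual group of $\Gamma$. The mean of $\Theta$ against this density is
\[
\sum_{s\ne0}\epsilon^{|s|}\frac{r(\xi_s)}{\nu(\xi_s)}
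\ge c\epsilon nL^2-C\epsilon^2nL^2\sum_{m\ge1}(3/\lambda)^m .
\]
Here the first term comes from $|s|=1$, and the second uses that each pair $(i,m)$ with $m\ge1$ corresponds to at most $4\cdot3^{m-1}$ vectors $s$. Since $\lambda>3$, a small fixed $\epsilon$ makes the mean $\gtrsim nL^2$. Choose $\chi$ with $\operatorname{Re}\Theta(\chi)\gtrsim nL^2$. Replacing each of $f,g$ by plus or minus its real or imaginary part, we obtain real functions with $|f|\le1_F$, $|g|\le1_G$ and
\begin{equation}\label{low}
\av{\HH f,g}\gtrsim n\,\delta^4L^2 .
\end{equation}

\subsection*{The upper bound}
We count as in \cite{Hu}. Let $Q=[0,L+1)^2$, which contains $F\cup G$. Only rectangles $R$ meeting both $F$ and $G$ contribute to $\Lambda_\cS^{a,b}$. For such $R$ there are $p\in\mathcal X$ and $z\in\mathcal Z$ such that the $i$th side of $R'=R\cap Q$ has length at least $|p_i-z_i|/2\ge\delta$. Hence $|R'|\ge1/4$.

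The points of $\mathcal X\cup\mathcal Z$ whose $\delta$-squares meet $R'$ lie in a rectangle of area at most $4|R'|$. A rectangle of area less than $1$ contains at most one point of $\Gamma$. So there are at most $4|R'|+1\le8|R'|$ such points. With $\theta_R=|R'|/|R|$, both $\av{1_F}_R$ and $\av{1_G}_R$ are therefore at most $8\delta^2\theta_R$. By \eqref{orlicz} and $\log(1/\delta)\simeq n$,
\[
\|f\|_{a,R}\|g\|_{b,R}\lesssim_{a,b}\delta^4\theta_R^2\log^{a+b}\frac e{\delta^2\theta_R}
\lesssim_{a,b}\delta^4n^{a+b}\theta_R^{3/2}.
\]
Since $\theta_R\le\MM1_Q$ on $R$, sparseness gives
\begin{equation}\label{up}
\Lambda^{a,b}_\cS(f,g)\lesssim_{a,b}\delta^4n^{a+b}\sum_{R\in\cS}\int_{E_R}(\MM1_Q)^{3/2}
\lesssim n^{a+b}\delta^4L^2 .
\end{equation}
Set $f_n(x)=\delta^{-2}f((L+1)x)$ and $g_n(x)=\delta^{-2}g((L+1)x)$. Then \eqref{low} and \eqref{up} give Theorem~\ref{B}.\qed

\begin{thebibliography}{99}
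\bibitem{BCOR} A. Barron, J. M. Conde-Alonso, Y. Ou and G. Rey, \emph{Sparse domination and the strong maximal function}, Adv. Math. 345 (2019); arXiv:1811.01243.
\bibitem{BP} A. Barron and J. Pipher, \emph{Sparse domination for bi-parameter operators using square functions}, arXiv:1709.05009.
\bibitem{Buc} S. M. Buckley, \emph{Estimates for operator norms on weighted spaces and reverse Jensen inequalities}, Trans. Amer. Math. Soc. 340 (1993).
\bibitem{Bur} D. L. Burkholder, \emph{Sharp inequalities for martingales and stochastic integrals}, Ast\'erisque 157--158 (1988).
\bibitem{ChF} S.-Y. A. Chang and R. Fefferman, \emph{A continuous version of duality of $H^1$ with BMO on the bidisc}, Ann. of Math. 112 (1980).
\bibitem{CWW} S.-Y. A. Chang, J. M. Wilson and T. H. Wolff, \emph{Some weighted norm inequalities concerning the Schr\"odinger operators}, Comment. Math. Helv. 60 (1985).
\bibitem{CLR} J. M. Conde-Alonso, E. Lorist and G. Rey, \emph{Cancellative sparse domination}, arXiv:2603.08446.
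\bibitem{CoF} A. C\'ordoba and R. Fefferman, \emph{A geometric proof of the strong maximal theorem}, Ann. of Math. 102 (1975).
\bibitem{FS} C. Fefferman and E. M. Stein, \emph{Some maximal inequalities}, Amer. J. Math. 93 (1971).
\bibitem{HP} P. Hagelstein and I. Parissis, \emph{Solyanik estimates in harmonic analysis}, arXiv:1310.3771.
\bibitem{Hu} B. Hu, \emph{Sparse domination and the bi-parameter Hilbert transform}, arXiv:2610.04812.
\bibitem{Hy} T. Hyt\"onen, \emph{The sharp weighted bound for general Calder\'on--Zygmund operators}, Ann. of Math. 175 (2012).
\bibitem{Pe} S. Petermichl, \emph{The sharp bound for the Hilbert transform on weighted Lebesgue spaces in terms of the classical $A_p$ characteristic}, Amer. J. Math. 129 (2007).
\bibitem{Pi} J. Pipher, \emph{Bounded double square functions}, Ann. Inst. Fourier 36 (1986).
\bibitem{PWX} J. Pipher, L. A. Ward and X. Xiao, \emph{Geometric-arithmetic averaging of dyadic weights}, Rev. Mat. Iberoam. 27 (2011).
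\bibitem{So} F. Soria, \emph{A remark on $A_1$-weights for the strong maximal function}, Proc. Amer. Math. Soc. 100 (1987).
\end{thebibliography}

\end{document}
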